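\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rema}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}

\title{\bf Tensor products of degenerate modules for the two-parameter $\W_\infty$-algebra and HOMFLYPT skein categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
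\maketitle

\begin{abstract}
Let $\W(c,\lambda)$ be the universal two-parameter $\W_\infty$-algebra at generic values of the parameters. We prove that its six minimal modules generate a semisimple ribbon category under the $P(z)$-tensor product. Up to an explicit rescaling of the braiding and the twist, this category is the product of three HOMFLYPT skein categories. Its simple objects are irreducible modules indexed by triples of bipartitions. The minimal modules are not $C_1$-cofinite, and the category does not have moderate growth.
\end{abstract}

\section{Introduction}

The vertex operator algebra $\W(c,\lambda)$ has one generating field of each weight $2,3,4,\dots$ and interpolates the principal $\W$-algebras $\W_N$ of $\mathfrak{sl}_N$. Gaberdiel and Gopakumar \cite{GG} studied it as the chiral algebra of minimal model holography, and Linshaw \cite{L} constructed it mathematically. The pair $(c,\lambda)$ determines $N$ only as a root of a cubic, so three values $\mu_1,\mu_2,\mu_3$ of $N$ give the same algebra. This is the triality of \cite{GG}, where each $\mu_i$ is attached to a conjugate pair of \emph{minimal} modules.

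In physics, the fusion products of minimal modules are expected to decompose into irreducible \emph{degenerate} modules labelled by three pairs of Young diagrams. Each of the three families should fuse like the tensor representations of a general linear group of large rank, and different families should be mutually local up to scalars. See \cite{GG}, Proch\'azka \cite{P} and, for the truncations of the algebra, Gaiotto and Rap\v{c}\'ak \cite{GR}.

The general theory of tensor products of modules is due to Huang, Lepowsky and Zhang \cite{HLZ}, and Huang \cite{H2} proved that the $C_1$-cofinite grading-restricted generalized modules always form a braided tensor category. This applies to the degenerate modules of $\W_N$; see \cite{AFO} for their fusion at irrational levels. It cannot apply to those of $\W(c,\lambda)$. The inequality
\begin{equation}\label{nahm0}
\dim (A\boxtimes B)/C_1(A\boxtimes B)\le \dim A/C_1(A)\cdot \dim B/C_1(B),
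\end{equation}
found by Nahm \cite{N} and proved in \cite{H2} (see also \cite{Mi}), bounds the number of summands of $X^{\boxtimes n}$ exponentially when $X$ is $C_1$-cofinite. For a minimal module the expected fusion rules give instead $\dim\End(X^{\boxtimes n})=n!$. For the same reason, the rigidity theorems of Etingof and Penneys \cite{EP} and of McRae \cite{Mc}, which assume moderate growth, are not available. To our knowledge, no tensor category containing the minimal modules has been constructed before.

In this paper, we construct this category and determine it for generic $(c,\lambda)$, that is, outside a countable union of algebraic curves. Put
\begin{equation}\label{param}
\sigma=\mu_1\mu_2\mu_3,\qquad q_i=e^{-\pi\ii\mu_i/\mu_{i+1}},\qquad \tau_i=-e^{\pi\ii\mu_i},
\end{equation}
with indices modulo $3$, and let $\Hc(q,\tau)$ be the HOMFLYPT skein category. Theorem \ref{main} gives a fully faithful monoidal functor from
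\[
\Hc(q_1,\tau_1)\boxtimes\Hc(q_2,\tau_2)\boxtimes\Hc(q_3,\tau_3)
\]
to a braided monoidal category of $\W(c,\lambda)$-modules. It sends the generators to minimal modules, simple objects to irreducible modules and duals to contragredients, and it preserves the braiding up to an explicit bicharacter of $\Z^3$. The expected fusion rules and mutual locality follow. We do not treat special parameters, such as those on the truncation curves.

We replace $C_1$-cofiniteness by a weaker condition, called finite order, in which one also divides by a bounded number of nonnegative modes of the fields of high weight. The tensor product is obtained from an analogue of \eqref{nahm0} by the method of \cite{H2} and \cite{H3}, where such an inequality bounds all surjective products uniformly. For associativity we use differential equations as in \cite{H1} and the composition of conformal blocks as in \cite{KL} and \cite{Mo}.

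In Section 2, we introduce modules of finite order. In Section 3, we prove the inequality and construct tensor products. The braided monoidal structure is obtained in Section 4. These three sections apply to any vertex operator algebra $V=\coprod_{n\in\N}V_{(n)}$ with $V_{(0)}=\C\one$. In Section 5, we construct the minimal modules, and in Section 6 we determine the category that they generate. We write $\ii=\sqrt{-1}$.

\section{Modules of finite order}

In this section, we fix notation and define the class of modules that we use.

A \emph{module} is a lower-bounded generalized $V$-module $M=\coprod_{h\in\C}M_{[h]}$. We write $M'$ for its contragredient, $\overline M=\prod_h M_{[h]}$, $\pi_h$ for the projection to $M_{[h]}$, and $|w|=\Re(\wt w)$. Our convention for modes is $Y(a,x)=\sum_j a_jx^{-j-1}$. The space $C_1(M)$ is spanned by the $a_{-1}w$ with $a\in V_+=\coprod_{n>0}V_{(n)}$, and it contains $a_jw$ for all such $a$ and all $j<0$. Intertwining operators may contain logarithms.

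If a rational function $f$ has the expansion $\sum_j f_j(x-z)^j$ at $z$, we put $a[f]_z=\sum_jf_ja_j$. Using the expansion of $f$ at $\infty$ in powers of $x$, we define in the same way an operator $a[f]_\infty$ on $\overline M$, with transpose $a[f]_\infty^*$ on $M'$. It involves only the $a_j$ with $j\le\deg f$. For modules $A,B$ and $g\in\C[x^{\pm1},(x-1)^{-1}]$, let $a[g]=a[g]_1\otimes1+1\otimes a[g]_0$ on $A\otimes B$.

Evaluation at $x=1$ identifies the intertwining operators $\Y$ of type $\binom{M}{A\,B}$ with the linear maps $I:A\otimes B\to\overline M$ such that
\begin{equation}\label{intmap}
I\circ a[g]=a[g]_\infty\circ I
\end{equation}
for all $a$ and $g$ \cite[Part III]{HLZ}. The inverse is given by
\begin{equation}\label{fromI}
\Y(w_1,x)w_2=x^{L(0)}I(x^{-L(0)}w_1\otimes x^{-L(0)}w_2).
\end{equation}
The Jacobi identity for \eqref{fromI} is obtained by conjugating \eqref{intmap} with $x^{L(0)}$, and the $L(-1)$-derivative property is the case $a=\omega$, $g=x$. Of the module axioms for $M$, this uses only the grading and the commutators $[L(0),a_j]$.

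\begin{defn}
Let $k\in\N$ and $m\ge k+2$. A pair $(a,j)$ with $a\in V_+$ homogeneous is \emph{$(k,m)$-admissible} if either $j=-1$, or $0\le j\le k$ and $\wt a\ge m$. Let $C_{k,m}(M)$ be the span of the $a_jw$ for admissible $(a,j)$ and $w\in M$. The module $M$ has \emph{order at most $k$} if $\dim M/C_{k,m}(M)<\infty$ for all $m\ge k+2$. We denote by $\F$ the category of modules of finite order.
\end{defn}

The category $\F$ contains $V$ and is closed under finite direct sums and quotients.

\begin{prop}\label{span}
Let $M^0$ be a graded complement of $C_{k,m}(M)$. Then $M$ is spanned by products of admissible modes applied to $M^0$. In particular, if $M\in\F$, then $M$ is finitely generated, $\dim\coprod_{\Re h\le N}M_{[h]}<\infty$ for every $N$, and the Jordan blocks of $L(0)$ have bounded size.
\end{prop}
\begin{proof}
An admissible mode raises weights by a positive integer, so the first assertion follows by induction on $|w|$. The admissible modes that raise weights by a given amount span a finite-dimensional space, and the nilpotent part of $L(0)$ is a module endomorphism. This gives the rest.
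\end{proof}

\section{A Nahm inequality and $P(z)$-tensor products}

In this section, we prove that tensor products exist in $\F$. Let $A$ and $B$ have order at most $k$, and let $m\ge 2k+3$.

A \emph{test pair} is a pair $(a,g)$ with $g=(x-1)^jx^{j+1}$ or $g=x^j(x-1)^{j+1}$, where $(a,j)$ is $(k,m)$-admissible. Thus either $\deg g=-1$, or $\deg g\le2k+1$ and $\wt a\ge m$. Let
\[
K=\{\varphi\in(A\otimes B)^*\mid \varphi\circ a[g]=0\text{ for all test pairs }(a,g)\}.
\]

\begin{lemma}\label{K}
$\dim K\le\dim A/C_{k,m}(A)\cdot\dim B/C_{k,m}(B)$.
\end{lemma}
\begin{proof}
For $g=(x-1)^jx^{j+1}$, the vector $a[g](w_1\otimes w_2)$ is the sum of $a_jw_1\otimes w_2$ and terms containing modes $a_p$ with $p>j$. These terms have smaller total weight. The other choice of $g$ gives $\pm w_1\otimes a_jw_2$ in the same way. By induction on the total weight, an element of $K$ is determined by its restriction to $A^0\otimes B^0$.
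\end{proof}

Let $D$ be the transpose of $\omega[x]=(L(0)+L(-1))\otimes1+1\otimes L(0)$. Let $H$ be the set of $h\in\C$ such that $K$ contains a nonzero generalized eigenvector of $D$ with eigenvalue $h$. By the lemma, $H$ is finite.

A \emph{surjective product} of $A$ and $B$ is a module $Q$ with an intertwining operator of type $\binom{Q}{A\,B}$ whose coefficients span $Q$.

\begin{thm}\label{nahm}
For every surjective product $Q$ of $A$ and $B$,
\[
\dim Q/C_{2k+1,m}(Q)\le\dim A/C_{k,m}(A)\cdot\dim B/C_{k,m}(B),
\]
and the weights of $Q/C_{2k+1,m}(Q)$ lie in $H$. In particular, $Q\in\F$.
\end{thm}
\begin{proof}
By \eqref{intmap}, the map $\xi\mapsto\xi\circ I$ from $Q'$ to $(A\otimes B)^*$ intertwines $L(0)$ with $D$. Its kernel is therefore $L(0)$-stable, and so annihilates all coefficients of \eqref{fromI}. Hence the map is injective. By \eqref{intmap} again, it sends the annihilator of $C_{2k+1,m}(Q)$ into $K$.
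\end{proof}

\begin{thm}\label{exist}
There is a surjective product $(A\boxtimes B,\Y_\boxtimes)$ such that every intertwining operator of type $\binom{M}{A\,B}$, for any module $M$, is $f\circ\Y_\boxtimes$ for a unique module map $f:A\boxtimes B\to M$.
\end{thm}
\begin{proof}
Between two surjective products there is at most one module map compatible with the intertwining operators, and it is onto. Any two surjective products are quotients of a third, namely the span of the coefficients of the diagonal intertwining operator in their direct sum. So the isomorphism classes form a directed inverse system.

By Theorem \ref{nahm} and Proposition \ref{span}, the weights of every member $Q$ lie in $H+\N$, and $\dim Q_{[h]}$ is bounded independently of $Q$. Thus the system is eventually constant in each weight. Let $A\boxtimes B$ be the direct sum over $h$ of the limits. Each component of a Jacobi identity involves finitely many weights, so this is again a surjective product. It is universal because the coefficients of any intertwining operator span a surjective product.
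\end{proof}

In particular, $A\boxtimes B$ with $\Y_\boxtimes(\cdot,z)\cdot$ is a $P(z)$-tensor product for every $z\in\C^\times$.

\section{Convergence and associativity}

In this section, we prove that $\F$ is a braided monoidal category.

\subsection{Differential equations}

Let $M_0,\dots,M_n\in\F$ and $T=M_0'\otimes M_1\otimes\dots\otimes M_n$. We call $w=\xi\otimes w_1\otimes\dots\otimes w_n$ \emph{homogeneous} if all its factors are, and let $T_N$ be the span of those with $|\xi|\le N$. A superscript $(i)$ denotes the action on $M_i$. Let $\mathrm{Conf}_n$ be the space of $n$ distinct points of $\C$, with universal cover based at the real chamber $z_1>\dots>z_n$.

\begin{defn}
A \emph{block} with inputs $M_1,\dots,M_n$ and output $M_0$ is a linear map $\Phi$ from $T$ to the holomorphic functions on this cover such that $\partial_{z_i}\Phi(w)=\Phi(L(-1)^{(i)}w)$ and
\begin{equation}\label{ward}
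\sum_{i=1}^n\Phi(a[f]_{z_i}^{(i)}w)=\Phi(a[f]_\infty^*w)
\end{equation}
for all $a\in V$ and all rational $f$ with poles only at $z_1,\dots,z_n,\infty$.
\end{defn}

We also regard $\Phi(w_1\otimes\dots\otimes w_n)$ as a function with values in $\overline{M_0}$. A block is determined by its value at one point. Hence for $n=1$ blocks correspond to module maps, and for $n=2$ they are the functions $e^{z_2L(-1)}\Y(w_1,z_1-z_2)w_2$ for intertwining operators $\Y$.

Let $S\subset\{1,\dots,n\}$ be an interval with at least two elements and last element $s$. Write $z_i=z_s+\ep t_i$ for $i\in S$, with $t_s=0$, and let $y$ be the configuration formed by $z_s$ and the $z_l$, $l\notin S$. Let $R$ be the ring obtained from $\C[\ep^{1/2},y,t]$ by inverting, for $i\ne l$, the $t_i-t_l$ with $i,l\in S$ and the $z_i-z_l$ with $l\notin S$. Its elements are holomorphic in $\ep^{1/2}$ at $0$. For homogeneous $w$, put
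\[
\nu(w)=\sum_{i\in S}\wt w_i+\frac12\sum_{l\notin S}\wt w_l,\qquad \hat\Phi(w)=\ep^{\nu(w)}\Phi(w).
\]

\begin{lemma}\label{lattice}
For each $N$ there are homogeneous $w^1,\dots,w^r\in T_N$ with the following property. For every homogeneous $w\in T_N$, the identities \eqref{ward} imply a relation $\hat\Phi(w)=\sum_l c_l\hat\Phi(w^l)$ with $c_l\in R$.
\end{lemma}
\begin{proof}
Let $k$ bound the orders of the $M_i$ and let $m=3n(k+1)$. Take for the $w^l$ a homogeneous basis of $T_N\cap(M_0'\otimes M_1^0\otimes\dots\otimes M_n^0)$. By induction on $\sum_{i\ge1}|w_i|$, it suffices to express $\hat\Phi(a_j^{(i)}w)$, for admissible $(a,j)$, by terms for which this sum is smaller.

Put $d=\wt a$, so that $d\ge3n(j+1)$. Let $f_0=(x-z_i)^j\prod_{l\ne i}(x-z_l)^{j+1}$ and
\[
f=\begin{cases}\ep^{d-|S|(j+1)}f_0&\text{if }i\in S,\\
\ep^{(d-1-j)/2}(x-z_s)^{d-n(j+1)}f_0&\text{if }i\notin S.\end{cases}
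\]
Multiply \eqref{ward} by $\ep^{\nu(w)}$. Since $\deg f\le d-1$, the right side involves only elements of $T_N$ with the same factors $w_1,\dots,w_n$, and its coefficients lie in $R$.

Let $f_{l,p}$ be the coefficient of $(x-z_l)^p$ in $f$. It vanishes for $p\le j$ unless $(l,p)=(i,j)$. On the left side, $\hat\Phi(a_p^{(l)}w)$ has the coefficient $\ep^{-(d-1-p)}f_{l,p}$ if $l\in S$, and $\ep^{-(d-1-p)/2}f_{l,p}$ if $l\notin S$. The first lies in $R$ because, in both cases, $f(z_s+\ep x)$ is divisible by $\ep^{d-1}$. The second lies in $R$ because the exponent of $\ep$ in the definition of $f$ is at least $(d-1-j)/2$. For $(l,p)=(i,j)$ the coefficient is a unit of $R$.
\end{proof}

Let $\Phi$ be a block with inputs $M_i$, $i\in S$, and output $M\in\F$. Let $\Psi$ be a block with output $M_0$ whose inputs are $M_1,\dots,M_n$ with those in $S$ replaced by $M$. For $w\in\bigotimes_{i\in S}M_i$ and $u$ in the tensor product $U$ of the other factors of $T$, define the series
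\begin{equation}\label{comp}
(\Psi\circ_S\Phi)(u\otimes w)=\sum_h\Psi\bigl(u\otimes\pi_h\Phi(w)(\ep t)\bigr)(y).
\end{equation}
We consider it on the region
\begin{equation}\label{region}
\max_{i\in S}|z_i-z_s|<\min_{l\notin S}|z_l-z_s|.
\end{equation}

\begin{prop}\label{conv}
\begin{enumerate}
\item For each block $\Theta$ and each $N$ there is a constant $C$ such that, for all homogeneous $w\in T_N$,
\[
\hat\Theta(w)=\sum_{\Re r\ge-C}\ \sum_{p\le C}c_{r,p}(y,t)\,\ep^r(\log\ep)^p.
\]
The coefficients are holomorphic, and the series converges absolutely on \eqref{region}.
\item The series \eqref{comp} converges absolutely on \eqref{region} and extends to a block.
\item The result of two successive compositions does not depend on the order in which they are performed.
\end{enumerate}
\end{prop}
\begin{proof}
Setting $\ep=1$ in Lemma \ref{lattice}, we see that the functions $\Theta(w^l)$ determine $\Theta$ on $T_N$ and satisfy linear systems $\partial_{z_i}F=A_iF$ with $A_i$ regular on $\mathrm{Conf}_n$. So the restrictions of blocks to $T_N$ form a finite-dimensional space, on which monodromy acts. Hence $\Theta(w)$ is a finite sum of Laurent series in $\ep$ multiplied by functions $\ep^r(\log\ep)^p$, and these series converge on \eqref{region}. Moreover,
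\[
\ep\,\partial_\ep\hat\Theta(w)=\nu(w)\hat\Theta(w)+\sum_{i\in S}t_i\hat\Theta(L(-1)^{(i)}w).
\]
Thus $F=(\hat\Theta(w^l))_l$ satisfies a system
\begin{equation}\label{ode}
\ep\,\partial_\ep F=AF
\end{equation}
with entries of $A$ in $R$. It follows that $F$ has moderate growth at $\ep=0$, locally uniformly in $(y,t)$. This bounds the exponents for the $w^l$, and Lemma \ref{lattice} gives the same bound for all $w$. This proves 1.

We have $\Phi(w)(\ep t)=\ep^{L(0)}\Phi(\ep^{-L(0)}w)(t)$. So by Proposition \ref{span}, \eqref{comp} is a finite sum of formal power series in $\ep$ multiplied by functions $\ep^r(\log\ep)^p$. It has the derivative property term by term. It also satisfies \eqref{ward} as a formal series. Indeed, by partial fractions we may assume that $f$ is either a negative power of $x-z_i$ with $i\in S$, or has no pole at these points. Expand $f$ in powers of $x-z_s$, at $\infty$ in the first case and at $z_s$ in the second, and apply \eqref{ward} for $\Phi$ and then for $\Psi$. Only finitely many terms contribute to each power of $\ep$.

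We thus obtain a formal solution of \eqref{ode}. The singularity is of the first kind in $\ep^{1/2}$, so this solution converges for small $\ep$, locally uniformly in the parameters \cite[Chapter 4]{CL}. By Lemma \ref{lattice}, so does \eqref{comp}. The systems $\partial_{z_i}F=A_iF$ continue the sum to a block, and 1 gives the convergence on \eqref{region}.

For 3, the two intervals are nested or disjoint. Scale them by independent variables $\ep$ and $\ep'$. Every block is holomorphic on the universal cover of a product of two small punctured discs, with finite-dimensional monodromy on $T_N$. So it has an absolutely convergent double expansion, which can be summed in either order. For both composites, this expansion is the one obtained by inserting projections $\pi_h$ and $\pi_{h'}$ at the two intermediate modules.
\end{proof}

\subsection{Factorization and the braided monoidal structure}

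\begin{thm}\label{fact}
Let $S=\{s-1,s\}$, $A=M_{s-1}$ and $B=M_s$. Every block $\Theta$ is equal to $\Psi\circ_S\Y_\boxtimes$ for a unique block $\Psi$ having the input $A\boxtimes B$ in place of $A$ and $B$.
\end{thm}
\begin{proof}
Uniqueness holds because the coefficients of $\Y_\boxtimes$ span $A\boxtimes B$. For existence, take $t=(1,0)$. For $u\in U$ and $w\in A\otimes B$, let $\varphi_h^u(w)$ be the coefficient of $\ep^h(\log\ep)^0$ in $\Theta(u\otimes\ep^{L(0)}w)$. For each $y$ we obtain $\varphi_h^u\in(A\otimes B)^*$. By the derivative property, the coefficient of $\ep^h(\log\ep)^p$ is $(D-h)^p\varphi_h^u/p!$. By Propositions \ref{span} and \ref{conv}, $\varphi_h^u$ is therefore a generalized eigenvector of $D$, and
\begin{equation}\label{expand}
\Theta(u\otimes\ep^{L(0)}w)=\sum_h(\ep^D\varphi_h^u)(w).
\end{equation}
Define $U_N$ in the same way as $T_N$, and put $\|u\|=\sum_{l\notin S}|w_l|$ for homogeneous $u\in U_N$. Proposition \ref{conv} also gives a constant $C$, depending on $N$, such that
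\begin{equation}\label{bound}
\varphi_h^u\ne0\quad\Longrightarrow\quad\Re h+\tfrac12\|u\|\ge-C.
\end{equation}

Let $\wt a=d$ and let $g\in\C[x^{\pm1},(x-1)^{-1}]$ have the expansion $\sum_jg_jx^j$ at $\infty$. Applying \eqref{ward} to $f=\ep^{d-1}g((x-z_s)/\ep)$, we obtain
\begin{equation}\label{compat}
\varphi_h^u\circ a[g]=\sum_{j\le\deg g}g_j\,\varphi_{h-(d-1-j)}^{a\{j\}u},
\end{equation}
where $a\{j\}=a[(x-z_s)^j]_\infty^*-\sum_{l\notin S}a[(x-z_s)^j]_{z_l}^{(l)}$. The operator $a\{j\}$ raises $\|u\|$ by at most $d-1$, and it preserves $U_N$ if $j\le d-1$. In particular, the sum is finite by \eqref{bound}.

Let $E_h$ be the span of the $\varphi_h^u$ for all $u$ and $y$. We show first that $E_h=0$ unless $h\in H+\N$, where $K$ and $H$ are as in Section 3 with $m=4k+5$. Suppose that $\varphi_h^u\notin K$. Then \eqref{compat}, for some test pair, produces a nonzero $\varphi_{h'}^{u'}$ with $u'\in U_N$ homogeneous and $h-h'$ a positive integer. The quantity in \eqref{bound} changes by at most $j-(d-1)/2\le-1$. So after finitely many steps we reach a nonzero element of $K$, and $h\in H+\N$.

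Next, $\dim E_h<\infty$ by induction on $\Re h$. Indeed, the maps $\varphi\mapsto\varphi\circ a[g]$ for test pairs have common kernel contained in $K$, take values in $\sum_{p\ge1}E_{h-p}$, and vanish on $E_h$ when $\wt a$ is large.

Let $P=\coprod_hE_h^*$, and let $a_j$ act on $P$ as the transpose of $\varphi\mapsto\varphi\circ a[x^j]$. These operators satisfy the vacuum property and the commutator formula, because the $a[x^j]$ do. By \eqref{compat}, the evaluation map $I:A\otimes B\to\overline P$ satisfies \eqref{intmap}. So \eqref{fromI} defines a map $\Y$ which satisfies the Jacobi identity and the derivative property, and whose coefficients span $P$.

To see that $P$ is a module, consider on $B\oplus P$ the difference $Z(x)$ between $Y(a_jb,x)$ and the $j$-th product of the fields $Y(a,x)$ and $Y(b,x)$. It vanishes on $B$, and by Dong's lemma it is local with $\Y(w_1,z)$. Hence $(x-z)^pZ(x)\Y(w_1,z)w_2=0$ for some $p$. The powers of $z$ are bounded below, so we can cancel $(x-z)^p$, and $Z(x)=0$ on $P$. Thus $P$ is a surjective product of $A$ and $B$.

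For $\zeta\in E_h^*$, put $\Psi(u\otimes\zeta)=\zeta(\varphi_h^u)$. Then \eqref{expand} reads
\[
\Theta(u\otimes w_1\otimes w_2)=\Psi(u\otimes\Y(w_1,\ep)w_2).
\]
The identities \eqref{ward} for $\Theta$ with $f$ regular at $z_{s-1}$, together with the commutator formula for $\Y$, give \eqref{ward} for $\Psi$ on the coefficients of $\Y$. The derivative property follows in the same way. So $\Psi$ is a block, and we pull it back along $A\boxtimes B\to P$.
\end{proof}

\begin{thm}\label{braided}
The category $\F$ with $\boxtimes$ is a braided monoidal category with unit $V$ and twist $\theta=e^{2\pi\ii L(0)}$. The associativity isomorphism identifies the product and the iterate of the operators $\Y_\boxtimes$, and the braiding is given by
\begin{equation}\label{braid}
\Rc\,\Y_\boxtimes(w_1,x)w_2=e^{xL(-1)}\Y_\boxtimes(w_2,e^{\pi\ii}x)w_1.
\end{equation}
\end{thm}
\begin{proof}
By Theorem \ref{fact}, every parenthesized tensor product of $M_1,\dots,M_n$ represents the functor sending $M_0$ to the space of blocks. The universal block is the corresponding composite of operators $\Y_\boxtimes$, which by Proposition \ref{conv} can be formed in any order. Define the associativity isomorphism to be the one that matches the two universal blocks for $n=3$. Then each edge of the pentagon matches universal blocks for $n=4$, so the pentagon commutes.

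Intertwining operators of type $\binom{M_0}{V\,M}$ or $\binom{M_0}{M\,V}$ correspond naturally to module maps $M\to M_0$. So $V\boxtimes-$ and $-\boxtimes V$ are isomorphic to the identity functor, and $\F$ is monoidal in the sense of \cite[Definition 2.1.1]{EGNO}.

Formula \eqref{braid} is analytic continuation along a half-turn. A half-turn of two adjacent points can be made inside the region \eqref{region} for this pair, hence term by term; the factor $e^{xL(-1)}$ accounts for the change of the last point. So on blocks with three inputs, the two half-turns act as $\Rc\boxtimes1$ and $1\boxtimes\Rc$. Their product, in which one point passes the other two, can be made with those two points close together, and so acts as the braiding with their tensor product. This proves both hexagon identities. Finally, $\Rc^2$ replaces $x$ by $e^{2\pi\ii}x$, so $\theta$ is a twist by \eqref{fromI}.
\end{proof}

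\section{The minimal modules for $\W(c,\lambda)$}

In this section, we construct the minimal modules and show that they have finite order.

We use the following results of Linshaw \cite{L}. There is a vertex operator algebra $\W(c,\lambda)$ over $\C[c,\lambda]$, of central charge $c$, freely generated by elements $W^2=\omega,W^3,W^4,\dots$ of weights $2,3,4,\dots$. The element $W=W^3$ is primary, with $W_5W=\frac c3\one$ and $W_3W=2\omega$. There is an automorphism $\iota$ with $\iota W^s=(-1)^sW^s$. The Shapovalov determinants are nonzero, and Zhu's algebra is commutative and generated by the images of the $W^s$. For $N\ge3$ and transcendental $\kappa$, the algebra $\W_N$ at level $\kappa-N$ is a quotient of the specialization at
\begin{equation}\label{curve}
c=(N-1)\Bigl(1-N(N+1)\frac{(\kappa-1)^2}{\kappa}\Bigr),\qquad
\lambda=\frac{N^2-1}{(N-2)(3N^2-N-2+c(N+2))}.
\end{equation}

Fix a countable field $\Bbbk\subset\C$ such that the structure constants lie in $\Bbbk[c,\lambda]$. We call $(c,\lambda)\in\C^2$ \emph{generic} if $c$ and $\lambda$ are algebraically independent over $\Bbbk$. From now on, $V$ is the specialization at a generic point. It is simple and $V_{(1)}=0$, so $V'\cong V$ by \cite{Li}.

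The second equation in \eqref{curve} is a cubic in $N$. Its roots $\mu_1,\mu_2,\mu_3$ satisfy
\[
\frac1{\mu_1}+\frac1{\mu_2}+\frac1{\mu_3}=0,\qquad c=(\mu_1-1)(\mu_2-1)(\mu_3-1),
\]
and they form a generic point over $\Bbbk$ of the quadric cone defined by the first equation. With $\sigma$ as in \eqref{param}, put
\[
e_i=\frac{\mu_i^2}{\sigma},\qquad h_i=\frac{1+\mu_i+e_i}{2},\qquad \gamma_i=1+\frac{\mu_i}{2}+2e_i.
\]

\begin{lemma}\label{conj}
If $Q$ is an irreducible module with finite-dimensional weight spaces, then $Q'\cong\iota^*Q$.
\end{lemma}
\begin{proof}
The lowest weight space of $Q$ is one-dimensional, since Zhu's algebra is commutative. Replace each $W^s$ by its quasi-primary component. On the lowest weight spaces of both $Q'$ and $\iota^*Q$, its zero mode acts by $(-1)^s$ times its eigenvalue on that of $Q$.
\end{proof}

\begin{prop}\label{minimal}
For $i=1,2,3$ there is an irreducible module $X_i$, with a lowest weight vector $v$ of weight $h_i$, such that
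\begin{equation}\label{small}
X_i=\C[L(-1)]v+C_1(X_i),\qquad L(-1)^{s-1}v\in(V_{(s)})_0v+C_1(X_i)\quad(s\ge2).
\end{equation}
The modules $X_i$ and $X_i'$ have order $0$.
\end{prop}
\begin{proof}
We first construct such a module for $\W_N$. Let $\kappa=b^2$ be transcendental over $\Bbbk$, let $\alpha=b^{-1}-b$, and let $J_1,\dots,J_N$ be orthonormal Heisenberg fields. Write
\[
(\alpha\partial+J_1)\cdots(\alpha\partial+J_N)=\sum_{s=0}^NU^s(\alpha\partial)^{N-s}.
\]
Then $U^1,\dots,U^N$ freely generate the tensor product of $\W_N$ with the Heisenberg algebra generated by $U^1$ (see \cite{FL}, \cite{AM}). The conformal vector is $\frac12\sum_lJ_l^2+\alpha\sum_l(\frac{N+1}2-l)\partial J_l$.

Let $v$ be the Fock vector of momentum $(b,0,\dots,0)$, and let $M$ be the module that it generates for this tensor product. Define $\tilde U^s$ in the same way from $J_2,\dots,J_N$, and put $v_s=\tilde U^s_{-1}v$. From $U^s=\tilde U^s+(\alpha\partial+J_1)\tilde U^{s-1}$ and $\alpha+b=b^{-1}$ we obtain, for $1\le s\le N$,
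\begin{equation}\label{miura}
U^s_jv=0\ \ (j\ge1),\qquad U^s_0v=b\,v_{s-1},\qquad U^s_{-1}v=v_s+b^{-1}L(-1)v_{s-1}.
\end{equation}
Hence $v_{s-1}=\sum_{r<s}(-L(-1)/b)^{s-1-r}U^r_{-1}v$. In particular, modulo $C_1(M)$, the vector $U^s_0v$ is a nonzero multiple of $L(-1)^{s-1}v$.

We claim that every $a_jv$ lies in the $L(-1)$-stable space $\C[L(-1)]v+C_1(M)$. We use induction on $\wt a$, and may take $a=U^s_{-p}a'$ with $p\ge1$. By the iterate formula and \eqref{miura}, $a_jv\equiv\pm b\,a'_{j-p}v_{s-1}$ modulo $C_1(M)$. After moving $L(-1)$ to the left, it remains to treat $a'_lU^r_{-1}v$ for $r<s$. For $r=0$ the induction hypothesis applies directly. For $r>0$, the commutator formula expresses this vector, modulo $C_1(M)$, by modes of the elements $a'_nU^r$, $n\ge0$, applied to $v$. These elements have weight less than $\wt a$, and the claim follows. The $a_jv$ span $M$ \cite[Proposition 4.5.6]{LL}, so $M=\C[L(-1)]v+C_1(M)$.

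Now $M=F\otimes X^N$, where $F$ is a Fock module and $X^N$ is the $\W_N$-module generated by $v$. The lowest weight of $X^N$ is $\frac12(1+N(\kappa-1)-\kappa/N)$. Projecting $F$ to its lowest weight space gives a map $M\to X^N$ that commutes with $L(-1)$ and sends $C_1(M)$ into $C_1(X^N)$. For $s\ge2$ it sends $U^s_0v$ into $u^s_0v+C_1(X^N)$, where $u^s$ is the component of $U^s$ in $\one\otimes\W_N$. So $X^N$ satisfies \eqref{small} for $2\le s\le N$.

We pass to generic $N$ by an ultraproduct, as Deligne \cite{D} does for symmetric groups. Regard $X^N$ as a module for the specialization \eqref{curve}. By the first part of \eqref{small}, the dimension of each level is bounded independently of $N$. Take the ultraproduct over $N$, level by level, for a nonprincipal ultrafilter. Each instance of the module axioms or of \eqref{small} involves finitely many levels. So we obtain a module satisfying \eqref{small} over the ultrapower ${}^*\C$, for the parameters \eqref{curve} with $N$ replaced by the class $N^*$ of the sequence $(N)$.

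The field ${}^*\C$ is algebraically closed and has the cardinality of $\C$, and $N^*,\kappa$ are algebraically independent over $\Bbbk$. So there is a $\Bbbk$-isomorphism ${}^*\C\to\C$ with $N^*\mapsto\mu_3$ and $\kappa\mapsto-\mu_1/\mu_2$. It takes the parameters to $(c,\lambda)$ and the lowest weight to $h_1$. Let $X_1$ be the irreducible quotient of the resulting $V$-module. Permuting the $\mu_i$ gives $X_2$ and $X_3$.

Finally, $C_{0,m}(X_i)$ is $L(-1)$-stable and contains $L(-1)^{m-1}v$, so it has finite codimension. The same holds for $X_i'\cong\iota^*X_i$.
\end{proof}

We call $X_i$ and $X_i'$ the \emph{minimal modules}. The next calculation goes back to \cite{GG}. We write $W(n)=W_{n+2}$, so that $[L(m),W(n)]=(2m-n)W(m+n)$.

\begin{prop}\label{null}
In $X_i$ we have
\[
W(-1)v=\beta_i\gamma_iL(-1)v,\qquad W(-2)v=\beta_i\bigl(L(-1)^2+2e_iL(-2)\bigr)v,
\]
where $(\beta_i\mu_i)^2=2\sigma/\prod_l(2-\mu_l)$.
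\end{prop}
\begin{proof}
We omit the index $i$. By \eqref{small} there are scalars such that $W(0)v=wv$, $W(-1)v=\alpha L(-1)v$ and $W(-2)v=\beta L(-1)^2v+\delta L(-2)v$. Applying $L(1)$ and $L(2)$ gives
\[
2h\alpha=3w,\qquad(4h+2)\beta+3\delta=4\alpha,\qquad6h\beta+(4h+c/2)\delta=6w.
\]
Thus $(2h+c)\delta=8h(h-1)\beta$. Since $ce=2h(\mu-1)$, we get $\delta=2e\beta$ and $\alpha=\beta\gamma$.

By the commutator formula, $[W(n),W(-n)]-\frac c3\binom{n+2}5$ is an odd cubic polynomial in $n$ with leading coefficient $L(0)/3$. So $[W(2),W(-2)]-2[W(1),W(-1)]=2L(0)$. On $v$ this reads $12w\beta(1+e)-6w\alpha=2h$, that is, $\beta^2\gamma(2-\mu)=1$. It remains to note that $\gamma_i=\mu_i^2\prod_{l\ne i}(2-\mu_l)/2\sigma$.
\end{proof}

Replacing $X_i$ by $X_i'$ changes the sign of $\beta_i$. We choose the notation so that $\beta_i\mu_i$ is independent of $i$.

\section{The ribbon category of degenerate modules}

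In this section, we first study products of two minimal modules and then determine the category that these modules generate.

\subsection{Products of two minimal modules}

\begin{prop}\label{two}
\begin{enumerate}
\item On $X_i\boxtimes X_i$, the map $\tilde\Rc=e^{-\pi\ii e_i}\Rc$ satisfies $\tilde\Rc-\tilde\Rc^{-1}=q_i-q_i^{-1}$.
\item For $i\ne j$, the double braiding on $X_i\boxtimes X_j$ is the scalar $e^{2\pi\ii\mu_i\mu_j/\sigma}$.
\item There are module maps $\eta:V\to X_i\boxtimes X_i'$ and $\rho:X_i\boxtimes X_i'\to V$ with $\rho\eta=1$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $P=X_i\boxtimes\tilde X$, where $\tilde X$ is a minimal module with data $\tilde v,\tilde h,\tilde\beta,\tilde\gamma$. Let $P_+$ be the span of the images of all modes that raise weights. Any graded complement of $P_+$ generates $P$ under these modes. For $\xi\in P'$ annihilating $P_+$, put
\[
F(x)=\langle\xi,\Y_\boxtimes(v,x)\tilde v\rangle.
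\]
Applying $L(-1)$ to $v$ or to $\tilde v$ replaces $F$ by $F'$ or $-F'$, respectively. So by \eqref{small} and the reduction in Lemma \ref{K} with $j=-1$, the function $F$ determines $\xi$. Applying $L(-2)$ to $v$ replaces $F$ by $\tilde hF/x^2-F'/x$. Also
\[
W(-1)\Y_\boxtimes(v,x)\tilde v=\Y_\boxtimes\bigl((W(-1)+xW(-2))v,x\bigr)\tilde v+\Y_\boxtimes(v,x)W(-1)\tilde v.
\]
Pairing with $\xi$ and using Proposition \ref{null}, we find that $F$ satisfies the Euler equation with indicial polynomial
\[
r(r-1)+2e_i(\tilde h-r)+(\gamma_i-\tilde\gamma\tilde\beta/\beta_i)r.
\]
Its roots are as follows:
\[
\begin{array}{c|cc}
\tilde X=X_i&e_i-\mu_i/\mu_{i+1},&e_i+1+\mu_i/\mu_{i+1}\\
\tilde X=X_j,\ j\ne i&\mu_i\mu_j/\sigma-1,&\mu_i\mu_j/\sigma+1+\mu_i/\mu_j\\
\tilde X=X_i'&-2h_i,&-e_i.
\end{array}
\]
In each row the roots are incongruent modulo $\Z$. Hence $P$ is a direct sum of two submodules $P_r$, indexed by the roots. Each $P_r$ is either zero or generated by its one-dimensional lowest weight space, which has weight $h_i+\tilde h+r$ and is spanned by the coefficient $p_r$ of $x^r$ in $\Y_\boxtimes(v,x)\tilde v$.

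In the first row, \eqref{braid} gives $\Rc p_r=e^{\pi\ii r}p_r$. So $\tilde\Rc$ acts on the two summands by $q_i$ and $-q_i^{-1}$, which proves 1.

In the second row, $X_i\boxtimes X_j\cong X_j\boxtimes X_i$, and only the first root is common to the two orders. The double braiding is $e^{2\pi\ii r}$ for this root, which proves 2.

In the third row, put $p=p_{-2h_i}$, a vector of weight $0$. Since $V\cong V'$, there is a nonzero map $\rho:P\to V$. It vanishes on $P_{-e_i}$, whose weights lie in $1+\mu_i+\N$. So we may assume that $\rho(p)=\one$.

Now take any $\xi\in(P_{[1]})^*$. It annihilates $C_1(P)$ and $W(-2)P$, since $P$ has no negative integer weights. Let $\Phi=\langle\xi,e^{z_2L(-1)}\Y_\boxtimes(v,z_1-z_2)\tilde v\rangle$. Applying $L(-2)$ to $v$ replaces $\Phi$ by $(h_i(z_1-z_2)^{-2}+(z_1-z_2)^{-1}\partial_2)\Phi$, and symmetrically for $\tilde v$. As $\tilde\beta=-\beta_i$, the identity \eqref{ward} for $a=W$ and $f=1$ becomes
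\[
\Bigl(\partial_1-\partial_2+\frac{2e_i}{z_1-z_2}\Bigr)(\partial_1+\partial_2)\Phi=0.
\]
But $(\partial_1+\partial_2)\Phi=\langle\xi,L(-1)p\rangle(z_1-z_2)^{-2h_i}$, and $2e_i-4h_i=-2(1+\mu_i)\ne0$. Therefore $L(-1)p=0$. By \cite{Li}, $a\mapsto a_{-1}p$ is then a module map $\eta$, and $\rho\eta=1$.
\end{proof}

The next argument, which expresses the identity through braidings, is the simplest case of the method of \cite{EP}.

\begin{prop}\label{rigid}
The module $X=X_i$ is dualizable in $\F$, with dual $X'$.
\end{prop}
\begin{proof}
We suppress associativity and unit isomorphisms. For $f\in\End(X\boxtimes X)$, let
\[
\mathrm{tr}(f)=(1\boxtimes\rho)(f\boxtimes1)(1\boxtimes\eta)\in\End X=\C.
\]
Then $\mathrm{tr}(1)=1$, so by Proposition \ref{two} one of $\mathrm{tr}(\Rc)$ and $\mathrm{tr}(\Rc^{-1})$ is nonzero. Naturality of the braiding gives
\[
\mathrm{tr}(\Rc)=(1\boxtimes\rho\Rc_{X,X'}^{-1})(\eta\boxtimes1),\qquad
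\mathrm{tr}(\Rc^{-1})=(1\boxtimes\rho\Rc_{X',X})(\eta\boxtimes1).
\]
So there is $\mathrm{ev}:X'\boxtimes X\to V$ with $(1\boxtimes\mathrm{ev})(\eta\boxtimes1)=1$. The other composite $g=(\mathrm{ev}\boxtimes1)(1\boxtimes\eta)$ is a scalar on $X'$ and satisfies $\mathrm{ev}(g\boxtimes1)=\mathrm{ev}$. Hence $g=1$.
\end{proof}

\subsection{The equivalence with skein categories}

The category $\Hc(q,\tau)$ is the additive Karoubi envelope of the $\C$-linear category of framed oriented tangles modulo three relations. The positive crossing minus the negative crossing is $q-q^{-1}$ times the identity, the positive curl is $\tau$, and the circle is $(\tau-\tau^{-1})/(q-q^{-1})$. It is a ribbon category generated by one object $E$.

Suppose that $q$ is not a root of unity and $\tau\notin\pm q^\Z$. We recall from \cite{B} that $\Hc(q,\tau)$ is then semisimple. Its simple objects $S(\alpha)$ are indexed by bipartitions $\alpha=(\alpha^+,\alpha^-)$, and their tensor product multiplicities are those of the corresponding rational $GL_N$-modules for large $N$. The object $S(\alpha)$ occurs in $E^{\otimes|\alpha^+|}\otimes(E^*)^{\otimes|\alpha^-|}$ and in no shorter word. Its twist is therefore computed in a product of two Hecke algebras, and is $\tau^{|\alpha|}$ times an even power of $q$, where $|\alpha|=|\alpha^+|+|\alpha^-|$.

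By genericity, these facts apply to the parameters \eqref{param}. The product of the three categories $\Hc(q_i,\tau_i)$ is graded by $\Z^3$, with the generators $E_i$ in the standard basis degrees. Let $\Hc$ be this product with the braiding in degrees $n,n'$ multiplied by $e^{\pi\ii(\mu\cdot n)(\mu\cdot n')/\sigma}$ and the twist in degree $n$ multiplied by $e^{\pi\ii(\mu\cdot n)^2/\sigma}$, where $\mu\cdot n=\sum_i\mu_in_i$.

\begin{thm}\label{main}
Let $(c,\lambda)$ be generic. There is a fully faithful braided monoidal functor $G:\Hc\to\F$ which preserves twists and satisfies $G(E_i)=X_i$. It sends duals to contragredients and simple objects to irreducible modules.

In particular, the minimal modules generate a semisimple ribbon category. Its simple objects are pairwise nonisomorphic irreducible $\W(c,\lambda)$-modules $L(\alpha_1,\alpha_2,\alpha_3)$, indexed by triples of bipartitions, and their fusion rules are products of three stable $GL_N$ multiplicities.
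\end{thm}
\begin{proof}
Consider the category of finitely supported $\Z^3$-graded objects of $\F$, with braiding and twist divided by the factors above, and place $X_i$ in the degree of $E_i$. By Proposition \ref{rigid}, $X_i$ is dualizable there, and the twists of $X_i$ and its dual both equal $e^{2\pi\ii h_i-\pi\ii e_i}=\tau_i$. By Proposition \ref{two}, its braiding satisfies the crossing relation, and taking a partial trace gives the value of the circle. The universal property of the tangle category \cite{S} yields a braided functor from $\Hc(q_i,\tau_i)$ that preserves twists. By Proposition \ref{two}, the images of the three functors centralize each other, so their product is braided. Forgetting the grading, we obtain $G$.

By duality and semisimplicity, $G$ is fully faithful if $\Hom(G(C),V)=0$ for every simple object $C=S(\alpha_1)\boxtimes S(\alpha_2)\boxtimes S(\alpha_3)$ other than the unit. The twist of $G(C)$ is $e^{\pi\ii\Delta}$, where
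\[
\Delta=\sum_i\Bigl(|\alpha_i|(1+\mu_i)+2k_i\frac{\mu_i}{\mu_{i+1}}\Bigr)+\frac{(\mu\cdot n)^2}{\sigma}
\]
for some $k_i\in\Z$ and $n\in\Z^3$. A nonzero map to $V$ forces $\Delta\in2\Z$. By genericity, $\Delta$ is then constant on the quadric cone. So its homogeneous part of degree one, $\sum_i|\alpha_i|\mu_i$, vanishes on the cone, and all the $\alpha_i$ are empty.

The essential image $\mathcal D$ of $G$ is therefore semisimple, and consists of the summands of finite sums of tensor products of minimal modules. By Lemma \ref{conj} and the universal property of $\boxtimes$, it is stable under $\iota^*$.

Let $M\in\mathcal D$ have dual $M^*$. For $Q\in\F$, duality and the symmetries of intertwining operators \cite[Part II]{HLZ} give natural isomorphisms
\[
\Hom(Q,M^*)\cong\Hom(Q\boxtimes M,V)\cong\Hom(Q,M').
\]
They are induced by a map $f:M^*\to M'$. The image of $f$ lies in $\F$, so its inclusion into $M'$ is $fg$ for some $g$. Then $fgf=f$, whence $gf=1$ and $f$ is injective. In the same way $M$ embeds in $(M^*)'$. Comparing the dimensions of the weight spaces, we get $M^*\cong M'$.

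Finally, let $M$ be a simple object of $\mathcal D$. Being finitely generated, it has an irreducible quotient module $Q$. By Lemma \ref{conj}, $Q\cong\iota^*Q'$ embeds in $\iota^*M'\in\mathcal D$. The composite $M\to Q\to\iota^*M'$ is a nonzero morphism from a simple object in a semisimple category, so it is split injective. Hence $M=Q$.
\end{proof}

\begin{rema}
The algebra $\End(X_i^{\boxtimes n})$ is the Hecke algebra of the symmetric group $S_n$ and has dimension $n!$. If $X_i$ were $C_1$-cofinite, \eqref{nahm0} would bound this dimension by $(\dim X_i/C_1(X_i))^{2n}$. So the minimal modules are not $C_1$-cofinite.
\end{rema}

\begin{rema}
Up to a framing factor, the invariant of a link colored by $X_i$ is its HOMFLYPT polynomial evaluated at $(q_i,\tau_i)$. The two variables vary independently with $(c,\lambda)$.
\end{rema}

\end{document}
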